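\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\D}{\mathbb D}
\newcommand{\DD}{\mathcal D}\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\inte}{\operatorname{int}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title[A smooth convex energy surface with only hyperbolic orbits]{A $C^\infty$ convex energy surface in $\R^4$ whose periodic orbits are all hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A long-standing conjecture asserts that every compact convex hypersurface in $\R^{2n}$ carries an elliptic closed characteristic. We construct a $C^\infty$ hypersurface in $\R^4$, with positive definite second fundamental form, all of whose closed characteristics are hyperbolic. Its flow has non-zero Lyapunov exponents almost everywhere. The main tool is a construction of $C^\infty$ infinitely renormalizable area-preserving maps with the same prescribed chaotic piece at every level.
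\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This paper constructs a smooth convex energy surface in $\R^4$ on which no periodic orbit is elliptic. The surface is $C^1$-close to an ellipsoid, and its flow is described through a disk-like global surface of section.

The motivation is the stability problem for convex Hamiltonian systems. Variational and holomorphic methods produce periodic orbits on every convex energy surface, and one of these orbits has long been expected to be elliptic. The Conley--Zehnder index alone does not decide this, since an orbit of odd index may be elliptic or negative hyperbolic. We show that the second possibility can occur for all such orbits at once.

\subsection{Elliptic orbits on convex hypersurfaces}
We call a compact connected hypersurface $\Sigma\subset\R^{2n}$ {\bf strictly convex} if its second fundamental form is definite. A closed characteristic is a periodic orbit on $\Sigma$ of a Hamiltonian having $\Sigma$ as a regular level. It is {\bf elliptic} if all its transverse Floquet multipliers lie on the unit circle, and {\bf hyperbolic} if none of them does. The conjecture that every strictly convex hypersurface has an elliptic closed characteristic is stated, for instance, in \cite{LongICM,LO}. The classical evidence is the following.

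\begin{thm}[Ekeland \cite{Ek}, Dell'Antonio--D'Onofrio--Ekeland \cite{DDE}, Long--Zhu \cite{LZ}]
A strictly convex hypersurface $\Sigma$ has an elliptic closed characteristic if it is $\sqrt2$-pinched, if $\Sigma=-\Sigma$, or if it has only finitely many closed characteristics.
\end{thm}

Extensions to dynamically convex Reeb flows are found in \cite{AM,CGG}. \c{C}ineli, Ginzburg and G\"urel \cite[Remark 1.4]{CGG} record that the conjecture is open even for non-degenerate flows on convex hypersurfaces in $\R^4$.

\subsection{Main results}
Our main result disproves the conjecture in the $C^\infty$ category.

\begin{thm}\label{main1}
There exists a $C^\infty$ strictly convex hypersurface $\Sigma\subset\R^4$ such that:
\begin{itemize}
\item[(i)] Every closed characteristic of $\Sigma$ is hyperbolic.
\item[(ii)] The transverse Lyapunov exponents are non-zero at almost every point.
\end{itemize}
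It can be chosen arbitrarily $C^1$-close to the ellipsoid $2\pi|z_1|^2+\pi|z_2|^2=2$.
\end{thm}

\begin{cor}\label{cor}
For every $m\geq1$ there exists a $C^\infty$ strictly convex hypersurface in $\R^{4m}$ without elliptic closed characteristics.
\end{cor}

The same construction gives an example in discrete time.

\begin{thm}\label{main2}
There exists a $C^\infty$ area-preserving diffeomorphism of $S^2$, isotopic to the identity, all of whose periodic points are hyperbolic.
\end{thm}

The closest earlier constructions are of two kinds. Katok \cite{Ka}, Przytycki \cite{Pr} and Berger--Turaev \cite{BT} obtain non-uniformly hyperbolic area-preserving maps from Anosov maps of the torus. Their examples keep degenerate periodic points or elliptic islands. Bowen--Franks \cite{BF} and Franks--Young \cite{FY} remove sinks and sources by an infinite nesting of periodic disks, obtaining $C^1$ and $C^2$ maps. The $C^\infty$ example of Gambaudo, van Strien and Tresser \cite{GST} uses strong dissipation. Nesting round disks loses smoothness because $N$ disjoint congruent disks have radius $O(N^{-1/2})$; compare \cite[Section 1.4]{BT}.

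\subsection{Sketch of proof of Theorem \ref{main1}}
Our construction resembles the picture used by de Paulo, Hryniewicz, Kim and Salom\~ao \cite[Sections 4 and 5]{dPHKS} for real-analytic Reeb flows. There, hyperbolic orbits with coincident stable and unstable branches cut out an invariant region, whose return map is studied by collapsing the boundary circles to periodic punctures. When the branches do not coincide, invariant cones come from a twist of definite sign that dominates the other terms. In our flow, circles made of coincident branches, which we call walls, divide a disk into infinitely many chambers. After collapsing its walls, each chamber is the quotient of a torus, on which two twists preserve a cone field. The local model of a wall is the one in \cite{Pr,BT}, and the cone arguments are those of linked twist maps \cite{BE,Wo}.

Each chamber has three holes, permuted cyclically, and the next chamber lies in one of them. The first difficulty is to make this infinite tower smooth. Turaev \cite{Tu} observed that a vertical shear becomes $C^\infty$-small when the vertical direction is compressed much more than the horizontal one. In Section \ref{sec:smooth} we find a family of maps $M[\varphi]$, depending on one function of one variable, in which a return map of $M[\mathcal R\varphi]$ is an exact rescaled copy of $M[\varphi]$. The operator $\mathcal R$ contracts as strongly as we wish, and this yields a $C^\infty$ tower. The way in which the family encodes its own description is modelled on self-simulating tilings \cite{DRS}.

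The second difficulty is convexity. Around its long orbit the ellipsoid rotates by two full turns, so it can absorb a Hamiltonian whose concavity is less than two turns. In Section \ref{sec:convex} we build a chamber whose concavity is at most $3/2$ turns. Placing finitely many of these on top of the tower spreads the concavity of the rest over a long period. In Section \ref{sec:proof} we create the walls by a small perturbation and suspend the resulting disk map, in the spirit of \cite{ABHS}.

\subsection{Further questions}
Our flow has saddle connections, and the construction uses flat functions. We do not know whether a Kupka--Smale or a real-analytic example exists. Corollary \ref{cor} does not cover $\R^{4m+2}$.

\section{Basic definitions}\label{sec:def}

All maps are $C^\infty$. We identify $\R^2$ with $\C$ and let $X_G=i\nabla G$ be the Hamiltonian vector field of $G$. Thus $\pi|z|^2$ generates the rotation $e^{2\pi it}$. Let $\DD$ be the group of compactly supported area-preserving diffeomorphisms of $\R^2$. By theorems of Smale \cite{Sm} and Moser \cite{Mo}, every element of $\DD$ is the time-one map of a compactly supported Hamiltonian. We write $[a,b]=aba^{-1}b^{-1}$ and
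\[
V_\varphi(x,y)=(x,y+\varphi(x)),\qquad H_\psi(x,y)=(x+\psi(y),y).
\]
A matrix is called positive, or non-negative, if all its entries are.

\subsection{Nearly hyperbolic maps of the torus}
Let $\T=\R^2/\Z^2$ and $\iota(z)=-z$. Denote the fixed points of $\iota$ by $e_0=0,e_1,e_2,e_3$, and their complement by $\T^*$. A choice of {\bf bands} is a pair of sets $\mathcal V=\{x\in\pm A_1\}$ and $\mathcal H=\{y\in\pm A_2\}$, where $A_1,A_2\subset(0,\frac12)$ are closed intervals of positive length. A diffeomorphism $E=(E_1,E_2)$ of $\T^*$ is {\bf $\eta$-admissible} if it is $\eta$-close to the identity in $C^1$ and
\[
\partial_yE_1>0\ \text{ outside }\mathcal H,\qquad \partial_xE_2>0\ \text{ outside }\mathcal V.
\]

\begin{dfn}\label{def:nh}
A diffeomorphism $\hat g$ of $\T$ commuting with $\iota$ is {\bf nearly hyperbolic} if there exist bands, $\eta>0$, $n\ge1$ and a diffeomorphism $H$ commuting with $\iota$ with the following property. If $E$ is $\eta$-admissible and $F=HE\hat gH^{-1}$, then for each $z\in\T^*$ the matrix $DF^m(z)$ is positive for some $1\le m\le n$.
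\end{dfn}

\begin{lem}\label{lem:hyp}
Suppose that the map $F$ above preserves a smooth area form of finite area. Then its periodic points are hyperbolic. For almost every $z$, the ratio of the singular values of $DF^k(z)$ grows exponentially.
\end{lem}

\begin{proof}
Every forward orbit splits into segments of length at most $n$ with positive derivative. On a periodic orbit, two segments start at the same point. So the derivative of some return iterate is positive and has determinant $1$. It is hyperbolic by the Perron--Frobenius theorem.

Almost every orbit visits some compact subset of $\T^*$ with positive frequency. The matrices of the segments that meet this set can be chosen in a compact family of positive matrices. They contract the Hilbert metric of the positive quadrant by a uniform factor, and the other segments do not expand it. Hence the image of the quadrant narrows exponentially.
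\end{proof}

\begin{lem}\label{lem:crit}
Each of the following conditions implies that $\hat g$ is nearly hyperbolic.
\begin{itemize}
\item[(i)] $\hat g=VH$, where $H=(h(x,y),y)$ and $V=(x,v(x,y))$ commute with $\iota$, $h_x,v_y>0$ and $h_y,v_x\geq0$ everywhere, $h_y>0$ on $\mathcal H$, and $v_x>0$ on $\mathcal V$.
\item[(ii)] There are a compact set $U$ and $n\geq1$ such that $\hat g(U)$ misses the bands, $D\hat g$ is non-negative on $U$, and $D\hat g^n$ is positive on the closure of $\T\setminus U$.
\end{itemize}
\end{lem}

\begin{proof}
In case (i) we have $F=HEV$. Writing $DE=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, we find
\[
DF=\begin{pmatrix}h_x(a+bv_x)+h_y(c+dv_x)&(h_xb+h_yd)v_y\\ c+dv_x&dv_y\end{pmatrix}.
\]
The diagonal is positive for small $\eta$. Outside $\mathcal V$ we have $c>0$, while on $\mathcal V$ the term $dv_x$ dominates $|c|\leq\eta$. The upper right entry is treated in the same way, using $\mathcal H$.

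In case (ii) take $H=\id$. On $U$, the matrix $DF$ is the product of a positive matrix and an invertible non-negative one. Outside $U$, the matrix $DF^n$ is close to $D\hat g^n$.
\end{proof}

\subsection{Blocks and towers}

\begin{dfn}
A {\bf block} is a map $g\in\DD$ together with the following data.
\begin{itemize}
\item[(i)] A closed disk $\Delta$ containing the support of $g$, and disjoint closed disks $B_1,B_2,B_3\subset\inte\Delta$, called holes, occupying less than half of its area. We require $g(B_i)=B_{i+1}$, with indices mod $3$, and $g^3=\id$ on the holes.
\item[(ii)] Small open round disks $O_i$ of equal radius centered at the $e_i$, and an orientation-preserving diffeomorphism, called the chart,
\[
\Big(\T\setminus\bigcup_{i=0}^3 O_i\Big)\Big/\iota\ \longrightarrow\ \Delta\setminus\bigcup_{i=1}^3\inte B_i.
\]
It takes $\partial O_0$ to $\partial\Delta$ and $\partial O_i$ to $\partial B_i$. In this chart, $g$ is induced by a nearly hyperbolic map $\hat g$ which is a translation near each $\overline{O_i}$ and the identity near $\overline{O_0}$.
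\end{itemize}
\end{dfn}

The chart is not required to preserve area.

\begin{dfn}
Let $f'\in\DD$ be supported in a closed disk $\Delta'$. We say that $f\in\DD$ is obtained by {\bf inserting} $f'$ into a block $g$ if $f=g$ outside a compact subset of $\bigcup\inte B_i$, and there is an embedding $j\colon\Delta'\to\inte B_1$ with constant positive Jacobian such that
\[
f^3=jf'j^{-1}\ \text{ on }j(\Delta'),\qquad f^3=\id\ \text{ on }B_1\setminus j(\Delta').
\]
A {\bf tower} is a sequence $f_0,f_1,\ldots\in\DD$ with blocks $g_n$, with disks $\Delta_n$, such that $f_n$ is obtained by inserting $f_{n+1}$, with $\Delta'=\Delta_{n+1}$, into $g_n$.
\end{dfn}

\section{Smooth towers}\label{sec:smooth}

This section is devoted to the following statement. Its content is that $f_0$ is smooth, although it contains infinitely many blocks.

\begin{prop}\label{prop:tower}
There exists a tower.
\end{prop}

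\subsection{Commutators of shears}
A {\bf gate} is a map $[V_\varphi,H_\psi]^{\pm1}$ with $\varphi,\psi\in C_c^\infty(\R)$. It is supported in the product of the $\|\psi\|_\infty$-neighborhood of $\operatorname{supp}\varphi$ and the $\|\varphi\|_\infty$-neighborhood of $\operatorname{supp}\psi$. Let $\Gamma\subset\DD$ be the group generated by the gates, and let $\Gamma'$ be its commutator subgroup.

An {\bf expression} of $a\in\Gamma'$ is a formula $a=\prod_k[a_k,b_k]$ in which each $a_k$ and $b_k$ is written as a product of gates. Its length is the total number of these gates. Its {\bf shape} is what remains after forgetting the functions $\varphi,\psi$ in the gates. Let $\|a\|$ be the least length of an expression of $a$. This number is subadditive. It is invariant under conjugation by $(x,y)\mapsto(\alpha x+x_0,\beta y+y_0)$ for all $\alpha,\beta>0$.

\begin{lem}\label{lem:approx}
\begin{itemize}
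\item[(i)] On any compact set, any area-preserving affine map agrees with an element of $\Gamma'$.
\item[(ii)] Every element of $\DD$ is a $C^\infty$-limit of elements of $\Gamma$.
\item[(iii)] Let $\Omega\supset\{|z|\le\frac3{10}\}$ be a bounded open disk. Let $C_1,C_2,C_3$ be closed disks within distance $\frac1{100}$ of the points $0,\frac15,-\frac15$, and suppose they are translates of one another by the differences of these points. Suppose that $h\in\DD$ is supported in $\Omega$, permutes the $C_i$, and is a translation near each of them. Then $h$ is a $C^\infty$-limit of elements of $\Gamma$ that are supported in $\Omega$ and agree with $h$ on each $C_i$.
\end{itemize}
\end{lem}

\begin{proof}
Where $\psi$ is equal to a constant $s$ on a large enough interval, we have
\begin{equation}\label{eq:gate}
[V_\varphi,H_\psi](x,y)=(x,y+\varphi(x)-\varphi(x-s)).
\end{equation}
Taking $\varphi$ quadratic on a large interval, we obtain every affine vertical shear on a given compact set. Horizontal shears are obtained symmetrically. These shears generate the area-preserving affine group, which is perfect. This proves (i).

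We prove (iii); the proof of (ii) is the same without the disks $C_i$. By \eqref{eq:gate}, every small rigid motion of one disk is realized by a product of gates that are close to the identity and supported in a small square around it. Composing such moves, we can spin a disk by a full turn, or exchange two neighboring disks along half circles. These motions generate the framed braid group, which is the mapping class group of the disk with three holes \cite{FM}. After composing $h$ with an element of $\Gamma$, we may therefore assume that it is isotopic to the identity with compact support in $\Omega\setminus\bigcup C_i$. By Moser's theorem the isotopy may be taken area-preserving. It is then generated by a Hamiltonian $G_t$ that is supported in $\Omega$ and constant near each $C_i$.

Each $G_t$ is a $C^\infty$-limit of finite sums of products $\varphi(x)\psi(y)$ supported in $\Omega$, such that near each $C_i$ either one factor vanishes or both are constant. Taylor expansion gives
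\[
[V_{s\varphi},H_{s\psi}]=\id+s^2X_{\varphi\psi}+O(s^3)
\]
in every $C^k$-norm. For small $s$ this gate is supported in $\Omega$ and is the identity on the $C_i$. Euler's product formula for the flow of $G_t$ finishes the proof.
\end{proof}

\subsection{A block made of shears}

\begin{prop}\label{prop:block}
There exists a block $g_*\in\Gamma'$ whose disk is round and centered at $0$, whose holes are centered on the $x$-axis, and which is a translation near each hole.
\end{prop}

\begin{proof}
\emph{Step 1: a linked twist map.} Set $\nu=10^{-3}$. Choose an odd function $\varphi$ with $\varphi(s+\frac12)=\varphi(s)+\frac12$, such that $\varphi=0$ on $[-\nu,\nu]$, $\varphi'>0$ on $(\nu,\frac12-\nu)$, and $\varphi'/\varphi\to\infty$ as $s\downarrow\nu$. On $\T$, put $\rho(x,y)=(-y,x)$ and
\[
\hat g_0=V_\varphi H_\varphi=[\rho,H_\varphi^{-1}].
\]
Let $Q^\sigma$ be the union of the closed squares of half-side $\nu+\sigma$ centered at the $e_i$. The map $\hat g_0$ is a translation on each square of $Q^0$. It fixes $e_0$ and permutes the other $e_i$ cyclically.

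The matrix $D\hat g_0$ is non-negative, and $D\hat g_0^n(z)$ is positive once both shears have been applied at points where $\varphi'>0$. We claim that this happens for every $z\notin Q^0$. Suppose that the horizontal shear is never applied at such a point. Modulo $\frac12$, the coordinate $x$ is then constant along the orbit, and $y$ follows an orbit of the rotation by $\varphi(x)$ that stays in $[-\nu,\nu]$. This forces $\varphi(x)\in\frac12\Z$, and so $z\in Q^0$. The vertical shear is treated likewise.

\emph{Step 2: passing to the plane.} Choose an area-preserving diffeomorphism
\[
\kappa\colon\T^*/\iota\to\{\pi|\zeta|^2<\tfrac12\}\setminus\{0,\pm\tfrac15\}
\]
that conjugates $\rho$ to $-\id$ and has the following form for $|z|\leq10\nu$:
\[
\kappa(e_i+z)=q_i+\frac{z^2}{\sqrt2\,|z|}\quad(i\geq1),\qquad
\kappa(z)=\Big(\frac{1-\pi|z|^2}{2\pi}\Big)^{1/2}\frac{\bar z^2}{|z|^2}.
\]
Here $q_i\in\{0,\pm\frac15\}$. One constructs $\kappa$ on the quotients by $\rho$ and $-\id$, using Moser's theorem, and lifts it. Then $H_\varphi$ induces a map $h\in\DD$ that is a translation near each $q_i$. Let the disks $O_i$ have radius $\nu/4$.

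\emph{Step 3: approximation.} Fix $\sigma>0$ so small that $\varphi\leq\sigma/10$ and $\varphi\le\varphi'$ on $[0,\nu+2\sigma]$. Let $\varphi_1$ be a small function supported in $[\nu,\nu+3\sigma]$ and equal to $\varphi$ on $[0,\nu+2\sigma]$. Let $0\leq\chi\leq\nu$ be supported in $(-2\nu,2\nu)$ and equal to $\nu$ on $[-\frac32\nu,\frac32\nu]$. The gate
\[
S=H_{\varphi_1}\circ(V_\chi H_{\varphi_1}^{-1}V_\chi^{-1})
\]
is supported in the interior of $Z=[-3\nu,3\nu]\times[\frac\nu2,3\nu]$. Its second factor is the identity near the square $[-\nu-2\sigma,\nu+2\sigma]^2$.

For $i=0,1$, extend $z\mapsto\kappa(e_i+z)$ from a neighborhood of $Z$ to a map $\kappa_i\in\DD$, and put $S_i=\kappa_iS\kappa_i^{-1}$. Let $S_2,S_3$ be the translates of $S_1$ to $q_2,q_3$. Then
\[
h=h_{\rm out}S_0S_1S_2S_3,
\]
where $h_{\rm out}$ is a translation on the image of each square of $Q^{3\sigma/2}$, and the identity on the image of the square around $e_0$. Thus Lemma \ref{lem:approx}-(iii) applies to $h_{\rm out}$, with $C_1\cup C_2\cup C_3\cup(\R^2\setminus\Omega)\supset\kappa(Q^\sigma)$.

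Replace $h_{\rm out}$ by a close approximation given by that lemma. Replace $\kappa_0,\kappa_1$ by close approximations $\kappa_0',\kappa_1'\in\Gamma$, keeping $S_2,S_3$ equal to translates of $S_1$. We obtain $h'\in\Gamma$ close to $h$. Put
\[
g_*=[-\id,h'^{-1}].
\]
By Lemma \ref{lem:approx}-(i), we may replace $-\id$ in this formula by an element of $\Gamma$. So $g_*\in\Gamma'$. Let $H'$ be the lift of $h'$ close to $H_\varphi$. Then $g_*$ lifts to $\hat g=[\rho,H'^{-1}]$, which is close to $\hat g_0$ and equal to it near the $\overline{O_i}$.

\emph{Step 4: cones.} Choose an odd map $u\colon\T\to\R/\Z$, close to $y$ and equal to $y$ near the $\overline{O_i}$, as follows. In the local coordinate at $e_i$, $i=0,1$, it equals $y\circ\kappa_i'^{-1}\circ\kappa_i$ on $[-2\nu,2\nu]\times[\frac34\nu,2\nu]$. It has the same local expression at $e_1$, $e_2$ and $e_3$. Put $v=u\circ\rho$.

Then $(v,u)$ are coordinates on $\T$, close to $(x,y)$. The maps $\iota$, $\rho$ and the translations between the squares at $e_1,e_2,e_3$ have the same form in both systems. Write the area form as $w\,dv\wedge du$, where $w$ is $C^1$-close to $1$. On $Q^{\sigma/2}$ the map $H'$ is, up to a translation, the time-one flow of a Hamiltonian depending only on $u$. In local coordinates it is $(v,u)\mapsto(v',u)$, where
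\[
\int_v^{v'}w(s,u)\,ds=\varphi(u).
\]
Hence $\partial_vv'>0$ and
\[
w(v',u)\,\partial_uv'=\varphi'(u)-\int_v^{v'}\partial_uw\,ds\geq\varphi'(u)-|\varphi(u)|\geq0.
\]
So $DH'$ is non-negative and upper triangular on $Q^{\sigma/2}$. Consequently $D(\rho H'^{-1}\rho^{-1})$ is non-negative on $\rho H'(Q^{\sigma/2})$, and $D\hat g$ is non-negative on $U=Q^{\sigma/4}$.

By Step 1 and compactness, some $D\hat g_0^n$ is positive on the closure of $\T\setminus U$. Since $U$ does not depend on the approximation, the same holds for $\hat g$ in the coordinates $(v,u)$. Lemma \ref{lem:crit}-(ii), with thin bands around $\pm\frac14$, shows that $g_*$ is a block for the chart $\kappa\circ(v,u)^{-1}$.
\end{proof}

\subsection{A family that reproduces itself}
Write $Q_R=[-R,R]^2$. Let $\mathcal B_R$ be the set of smooth functions supported in $[-R,R]$ and bounded by $1$. By Lemma \ref{lem:approx}-(i) and rescaling, we can fix $Y_1,Y_2,Y_3\in\Gamma'$ and $0<\delta<\frac1{10}$ such that:
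\begin{itemize}
\item $Y_1(z)=z+5$ on $Q_8$;
\item $Y_2(z)=iz$ on $Q_3$;
\item $Y_3$ is supported in $Q_1$, and $Y_3(Q_{2\delta})\cap Q_{2\delta}=\emptyset$.
\end{itemize}
Put $\mathcal T=\{\id,Y_1^{\pm1},Y_2^{\pm1},Y_3^{\pm1}\}$ and $\ell_0=\sum_{T\in\mathcal T}\|T\|$.

An {\bf instruction} is a map $V_\varphi TV_\varphi^{-1}$ with {\bf type} $T\in\mathcal T$ and {\bf datum} $\varphi\in\mathcal B_1$. Fix $R_0$ such that all instructions are supported in $Q_{R_0}$. For $\varphi\in\mathcal B_1$, the map
\[
\widetilde V_\varphi=(V_\varphi Y_1V_\varphi^{-1})\,Y_1^{-1}
\]
agrees with $V_\varphi$ on $Q_3$. Both $\widetilde V_\varphi$ and its inverse are products of two instructions, with data $\varphi$ and $0$.

\begin{lem}\label{lem:compile}
Suppose that $a\in\Gamma'$ has an expression of length $\ell$ whose functions are supported in $[-\delta,\delta]$ and bounded by $\delta$. Then $a$ is a product of at most $100\ell$ instructions. The list of types depends only on the shape of the expression. Each datum is $0$ or, up to sign, one of the functions in the expression.
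\end{lem}

\begin{proof}
A gate $[V_\varphi,H_\psi]$ of the expression is supported in $Q_{2\delta}$. It agrees on $Q_1$ with $[\widetilde V_\varphi,Y_2\widetilde V_{-\psi}Y_2^{-1}]$, which is a product of $12$ instructions. Making this substitution in $a_k$ and $b_k$, we obtain maps $\tilde a_k,\tilde b_k$ that agree with $a_k,b_k$ on $Q_1$.

The errors outside $Q_1$ are removed by a classical commutator trick; see \cite{Ep}. If $c$ is supported in $Q_1$, then $bcb^{-1}$ depends only on $b|_{Q_1}$. Therefore
\[
[[\tilde a_k,Y_3],\tilde b_k]=[[a_k,Y_3],b_k]=[a_k,b_k].
\]
The last equality holds because $Y_3a_k^{-1}Y_3^{-1}$ is supported outside $Q_{2\delta}$, and so commutes with $a_k$ and $b_k$. The left side uses at most $52$ instructions for each gate of $a_k$ and $b_k$.
\end{proof}

\begin{prop}\label{prop:machine}
Let $g\in\Gamma'$ be supported in a closed disk $\Delta$. Suppose that $g$ has a periodic orbit $p_k=g^k(p_0)=(x_k,0)\in\inte\Delta$ of least period
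\[
N\geq100(\|g\|+\ell_0)+4,
\]
and that $g$ is a translation near each $p_k$. Then for every small $r>0$ there exist $F_0,F_1,\ldots\in\DD$ such that:
\begin{itemize}
\item[(i)] $F_n=g$ outside the squares $D_k=p_k+rQ_{R_0}$.
\item[(ii)] $F_n^N=j_nF_{n+1}j_n^{-1}$ on $D_0$, where $j_n$ is affine with positive determinant and $j_n(\Delta)\subset D_0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\lambda_k(z)=p_k+rz$ for $0\le k<N$. Take $r<1$ so small that the squares $D_k\subset\Delta$ are disjoint and $g$ is a translation on each of them. For a list $\tau=(T_0,\ldots,T_{N-1})\in\mathcal T^N$, put
\[
T_\tau=\prod_k\lambda_kT_k\lambda_k^{-1}.
\]

We claim that, for small $r$, the map $T_\tau$ has an expression of length $\ell_0$ whose shape does not depend on $\tau$. Fix a shortest expression of each $T\in\mathcal T$. The conjugates of one of its gates by the $\lambda_k$ have the form $[V_{\varphi_k},H_\psi]^{\pm1}$. The function $\psi$ is the same for all $k$, because the $p_k$ lie on the $x$-axis. Gates belonging to different $k$ have far apart supports when $r$ is small. Hence the product of these conjugates over any set of indices, possibly empty, is the single gate $[V_{\sum\varphi_k},H_\psi]^{\pm1}$. So $\prod_{k:\,T_k=T}\lambda_kT\lambda_k^{-1}$ has an expression with the same shape as that of $T$. Multiplying over $T\in\mathcal T$ proves the claim.

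Fix $R$ with $\Delta\subset Q_R$, and define
\[
M_\tau[\varphi]=g\,V_\varphi T_\tau V_\varphi^{-1},\qquad\varphi\in\mathcal B_R.
\]
For $0<\varepsilon\leq1$ let $S_\varepsilon(x,y)=(sx,s\varepsilon y)$. Conjugation by $S_\varepsilon$ replaces the functions in $V_\varphi$ and $H_\psi$ by
\begin{equation}\label{eq:scale}
\varphi^\varepsilon(x)=s\varepsilon\,\varphi(x/s)\qquad\text{and}\qquad s\,\psi(y/(s\varepsilon)),
\end{equation}
respectively. Fix $0<s<\min\{1,1/R\}$ so small that Lemma \ref{lem:compile} applies, for all $\varepsilon$, to the conjugates of a shortest expression of $g$ and of the above expressions of all $T_\tau$. Since $S_\varepsilon T_\tau S_\varepsilon^{-1}$ is supported in $Q_1$, we have
\[
S_\varepsilon M_\tau[\varphi]S_\varepsilon^{-1}=(S_\varepsilon gS_\varepsilon^{-1})\,\widetilde V_{\varphi^\varepsilon}\,(S_\varepsilon T_\tau S_\varepsilon^{-1})\,\widetilde V_{\varphi^\varepsilon}^{-1}.
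\]
By Lemma \ref{lem:compile} and the bound on $N$, after adding copies of the identity,
\begin{equation}\label{eq:program}
S_\varepsilon M_\tau[\varphi]S_\varepsilon^{-1}=P_{N-1}\cdots P_1P_0
\end{equation}
for some instructions $P_k$.

The list of types of the $P_k$ does not depend on $\tau$, $\varphi$ or $\varepsilon$. \emph{From now on we let $\tau$ be this list}, and we write $M=M_\tau$. Denote the datum of $P_k$ by $\varphi_k$. Two of the data equal $\varphi^\varepsilon$. The others do not depend on $\varphi$, and by \eqref{eq:scale} their $C^m$-norms are $O(\varepsilon^{-m})$. Define $\mathcal R_\varepsilon\colon\mathcal B_R\to\mathcal B_R$ by
\[
(\mathcal R_\varepsilon\varphi)(x)=\sum_kr\,\varphi_k\Big(\frac{x-x_k}r\Big).
\]
By the choice of $\tau$, we have $M[\mathcal R_\varepsilon\varphi]=g\prod_k\lambda_kP_k\lambda_k^{-1}$. This map equals $g$ outside the $D_k$. Since $g\lambda_k=\lambda_{k+1}$ on $Q_{R_0}$, equation \eqref{eq:program} gives
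\begin{equation}\label{eq:renorm}
M[\mathcal R_\varepsilon\varphi]^N=(\lambda_0S_\varepsilon)\,M[\varphi]\,(\lambda_0S_\varepsilon)^{-1}\qquad\text{on }D_0.
\end{equation}

Now $\mathcal R_\varepsilon\varphi=u_\varepsilon+\varepsilon L\varphi$, where $L$ is linear and independent of $\varepsilon$. There are constants $K_m$ with $\|L\varphi\|_{C^m}\leq K_m\|\varphi\|_{C^m}$ and $\|u_\varepsilon\|_{C^m}\leq K_m\varepsilon^{-m}$. Take $\varepsilon_n=2^{-n}$ and set
\[
\varphi^{(n)}=\sum_{k\geq n}\varepsilon_n\cdots\varepsilon_{k-1}\,L^{k-n}u_{\varepsilon_k}.
\]
The $C^m$-norm of the $k$-th term is at most $2^{-(k-n)(k-n-1)/2}K_m^{k-n+1}2^{km}$. So the series converges in every $C^m$. Its partial sums $\mathcal R_{\varepsilon_n}\cdots\mathcal R_{\varepsilon_k}(0)$ lie in $\mathcal B_R$. Thus $\varphi^{(n)}\in\mathcal B_R$ and $\varphi^{(n)}=\mathcal R_{\varepsilon_n}\varphi^{(n+1)}$. By \eqref{eq:renorm}, the maps $F_n=M[\varphi^{(n)}]$ and $j_n=\lambda_0S_{\varepsilon_n}$ have the required properties.
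\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tower}]
Let $g_*$ be the block of Proposition \ref{prop:block}, and let $q_1$ be the center of $B_1$. Choose $j(z)=q_1+\alpha z$, with $\alpha>0$, such that $j(\Delta)\subset\inte B_1$. Define
\[
g^{(1)}=g_*,\qquad g^{(d+1)}=g_*\,jg^{(d)}j^{-1}.
\]
Then $\|g^{(d)}\|\leq d\|g_*\|$. The point $p_0=j^{d-1}(q_1)$ has period $3^d$ under $g^{(d)}$. Its orbit lies on the $x$-axis, and $g^{(d)}$ is a translation near each point of this orbit. Since $3^d$ grows faster than $d$, Proposition \ref{prop:machine} applies to $g^{(d)}$ for large $d$. Take $r$ so small that $D_0\subset\inte j^{d-1}(B_1)$.

Suppose that a map $F\in\DD$ agrees with $g^{(d)}$ outside a compact subset of the $g^{(d)}$-orbit of $\inte j^{d-1}(B_1)$. If $d\geq2$, then $F$ is obtained by inserting $j^{-1}F^3j|_\Delta$ into $g_*$, and this new map has the same property with $d-1$ in place of $d$. Hence $F_n$ is obtained from $F_{n+1}$ by $d$ successive insertions into $g_*$, the last level being given by Proposition \ref{prop:machine}-(ii). The $F_n$ and the intermediate maps form a tower.
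\end{proof}

\section{Towers with almost convex generators}\label{sec:convex}

The {\bf concavity} $c(f)$ of $f\in\DD$ is the infimum of the numbers $a>0$ such that $f$ is the time-one map of a compactly supported Hamiltonian with $D^2G_t\geq-2\pi a\,\mathrm{Id}$ for all $t\in[0,1]$. It is finite and invariant under conjugation by orientation-preserving similarities. Concatenating and reparametrizing isotopies gives $c(ff')\leq c(f)+c(f')$. Cutting an isotopy into three parts shows that, if $c(f)<3a$, then $f$ is a product of three maps of concavity less than $a$.

\begin{prop}\label{prop:convex}
There exists a tower with $c(f_0)\leq\frac32$.
\end{prop}

The proof uses a second block.

\begin{lem}\label{lem:needle}
There exists a block $g=\tau_2\tau_1$, acting by isometries on its holes, such that $c(\tau_2)\leq\frac12$ and $\tau_1$ is generated by a compactly supported Hamiltonian $G$ with $D^2G\geq-2\pi\,\mathrm{Id}$. The flow of $G$ moves each hole isometrically, and $D^2G\geq0$ on the moving holes.
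\end{lem}

\begin{proof}
\emph{Step 1: two half twists.} Let $(r,\theta)$ be polar coordinates, with $\theta\in\R/\Z$. Consider the disk $D_1=\{r\leq3\}$ and the thin ellipse $D_2=\{\varrho\leq1\}$, where
\[
\varrho(z)^2=\frac{(\operatorname{Re}z-4)^2}{(7/2)^2}+\frac{(\operatorname{Im}z)^2}{b^2}
\]
and $b>0$ is small. They carry the involutions $\iota_1(z)=-z$ and $\iota_2(z)=8-z$. The set $\Lambda=D_1\cap D_2$ is disjoint from $\iota_1(\Lambda)$ and from $\iota_2(\Lambda)$. Let $A_1=\{1\leq r\leq3\}$ and $A_2=\{1-\sigma\leq\varrho\leq1\}$, with $\sigma>0$ small. Let $\vartheta\in\R/\Z$ be the \emph{clockwise} angle on the ellipses $\{\varrho=\mathrm{const}\}$, measured after making them round by an affine map. Define
\[
\tau_1(r,\theta)=(r,\theta+\psi(r)),\qquad\tau_2(\varrho,\vartheta)=(\varrho,\vartheta+\varphi(\varrho)).
\]
The profiles $\psi$ and $\varphi$, chosen in Step 3, are non-increasing. They equal $\frac12$ on the inner side of $A_1$ and $A_2$, respectively, and $0$ on the outer side.

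The holes are small round disks of equal radius centered at $\frac34$, $-\frac34$ and $\frac{29}4$. The map $g=\tau_2\tau_1$ permutes them cyclically, with derivatives $-\id,\id,-\id$. So $g^3=\id$ on them. Let $\Delta$ be a large disk.

\emph{Step 2: the chart.} We choose a chart $(x,y)$ with the following properties.
\begin{itemize}
\item[(a)] $D_1$ and $D_2$ correspond to $\{|y-\frac12|\leq\frac15\}$ and $\{|x-\frac12|\leq\frac15\}$. On them, $\iota_1$ and $\iota_2$ correspond to the translations by $(\frac12,0)$ and $(0,\frac12)$.
\item[(b)] On $A_1$, for the lift with $0<y<\frac12$, we have $y=(9-r)/20$. The function $\theta(x,r)$ satisfies $\theta_x>0$ and $|\theta_r|\leq\frac1{20}$.
\item[(c)] On $A_2$, for the lift with $0<x<\frac12$, we have $x=\frac{13}{10}-\varrho$. The function $\vartheta(y,x)$ satisfies $\vartheta_y>0$.
\end{itemize}
These conditions prescribe both coordinates on the two components of $A_1\cap A_2$, with the correct orientation. The level curves of $\varrho$ there are $C^1$-close to the real axis when $b$ is small. So $x$ extends around $A_1$, equivariantly under $\iota_1$, with $|\theta_r|\leq\frac1{20}$. Extend $y$ around $A_2$, equivariantly under $\iota_2$. Next extend the chart over $\Lambda$ minus its hole, and copy it to $\iota_1(\Lambda)$ and $\iota_2(\Lambda)$. What remains of each $D_k$ is an $\iota_k$-invariant disk, over which we extend equivariantly. Finally extend over the annulus $\Delta\setminus(D_1\cup D_2)$.

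\emph{Step 3: the twist condition.} In this chart $\tau_1$ lifts to a map $H=(h(x,y),y)$, which is a translation over each component of the complement of $A_1$. On $A_1$ we have $\theta(h,r)=\theta(x,r)+\psi(r)$, and so
\[
\theta_x(h,r)\,h_r=\psi'(r)+\theta_r(x,r)-\theta_r(h,r).
\]
By (a), the function $\theta_r$ is $\frac12$-periodic in $x$. Hence
\[
|\theta_r(x,r)-\theta_r(h,r)|\leq\min\{\tfrac1{10},\,C\dist(\psi,\tfrac12\Z)\},
\]
where $C$ depends only on the chart. Choose $\psi$ with $|\psi'|\leq\frac13$ and with $|\psi'|$ larger than this minimum on $(1,3)$. To do so, round the corners of the linear profile of slope $-\frac14$ by rapidly vanishing flat functions. Then $h_y>0$ over the interior of $A_1$.

Similarly, $\tau_2$ lifts to $V=(x,v(x,y))$, and $\vartheta_yv_x\geq|\varphi'|-C\dist(\varphi,\frac12\Z)$ on $A_2$. Choose $\varphi$ so steep that the right side is positive wherever $0<\varphi<\frac12$. By Lemma \ref{lem:crit}-(i), $g$ is a block.

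\emph{Step 4: concavity.} The map $\tau_1$ is generated by a radial Hamiltonian whose Hessian has the eigenvalues $2\pi\psi\geq0$ and $2\pi(\psi+r\psi')\geq-2\pi$. Its flow is a rotation on $\{r\leq1\}$ and the identity on $\{r\geq3\}$. This gives the assertions about $\tau_1$.

To treat $\tau_2$, move the center of $D_2$ to $0$. Then $D_2$ is the image of a round disk under $L_{s_0}$, where $L_s=\operatorname{diag}(e^s,e^{-s})$. Fix a smooth function $s(t)$ equal to $s_0$ for $t\leq1$ and to $0$ for $t\geq2$. For small $\varepsilon>0$, the ellipses
\[
L_{s(\varepsilon\log A)}\{\pi|z|^2=A\},\qquad A>0,
\]
foliate $\R^2\setminus\{0\}$. Let $\mathcal A$ be the function equal to $A$ on the ellipse of area $A$. It is a multiple of $\varrho^2$ near $D_2$, and it equals $\pi|z|^2$ outside a compact set. By scaling, its Hessian at each point is within $O(\varepsilon)$ of the Hessian of one of the forms $\pi|L_s^{-1}z|^2$, with $s$ in a compact interval. So $\mathcal A$ is convex for small $\varepsilon$. All orbits of its flow have period $1$. Since $\mathcal A$ is even, the time-$\frac12$ map is $-\id$.

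Define $\Xi$ by $\Xi'(\mathcal A)=\frac12-\varphi(\varrho)$. This derivative is non-negative and non-decreasing, so $\Xi(\mathcal A)$ is convex. Its time-one map is $-\tau_2$. Composing its flow with the rotation $e^{-\pi it}$, we obtain a compactly supported isotopy from $\id$ to $\tau_2$. Up to a constant, its Hamiltonian is $\Xi(\mathcal A(e^{\pi it}z))-\frac\pi2|z|^2$, whose Hessian is at least $-\pi\,\mathrm{Id}$. Hence $c(\tau_2)\leq\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:convex}]
Let $f'$ be the first map of a tower, with $c(f')<3a$ and $a\geq1$. Write $f'=f_3'f_2'f_1'$, where each $f_i'$ has a generating Hamiltonian with Hessian at least $-2\pi a\,\mathrm{Id}$. Let $g=\tau_2\tau_1$ be the block of Lemma \ref{lem:needle}. Let $j$ be a similarity that maps the disk of $f'$ and the supports of these Hamiltonians into $\inte B_1$. Put
\[
b_i=g^{i-1}jf_i'j^{-1}g^{1-i},\qquad f=\tau_2\tau_1b_1b_2b_3.
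\]
Then $f$ is obtained by inserting $f'$ into $g$, so it is the first map of a tower.

Run the isotopies of the $b_i$ inside the holes while the flow of $G$ moves the holes. The resulting Hamiltonian has Hessian at least $-2\pi a\,\mathrm{Id}$ on the moving holes, and it equals $G$ elsewhere. Thus $c(\tau_1b_1b_2b_3)\leq a$ and $c(f)\leq a+\frac12$.

Start from the tower of Proposition \ref{prop:tower}. Finitely many such steps bring the concavity below $3$. One more step, with $a=1$, finishes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

Let $\D=\{\pi|z|^2\leq1\}$. Near $\partial\D$ we use the coordinates $I=\pi|z|^2-1$ and $\theta=\arg z/2\pi$. The flow of a Hamiltonian $K$ is denoted by $\phi_K^t$.

\subsection{Walls and chambers}

\begin{prop}\label{prop:walls}
Let $f=f_0$ be the first map of a tower with $\Delta_0\subset\inte\D$. There exist arbitrarily $C^\infty$-small functions $K$ on $\D$ such that $F=\phi_K^1\circ f$ has only hyperbolic periodic points in $\inte\D$, and non-zero Lyapunov exponents almost everywhere. Near $\partial\D$ we can prescribe either of the forms
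\begin{equation}\label{eq:bdry}
K=2\beta I\cos2\pi\theta\qquad\text{or}\qquad K=\frac{2\beta I\cos2\pi\theta}{1-\beta\cos2\pi\theta},
\end{equation}
for some small $\beta>0$.
\end{prop}

\begin{proof}
Using the embeddings in the tower, regard $\Delta_n$ and the holes of $g_n$ as subsets of $\D$. The first $3^n$ iterates of $\Delta_n$ under $f$ are disjoint, and $f^{3^n}=f_n$ on $\Delta_n$.

Put $W_0=\partial\D$. For $n\geq1$, the map $f^{3^n}$ is the identity on the annulus between $\partial\Delta_n$ and the boundary of the first hole of $g_{n-1}$. Choose an essential circle $W_n$ in the interior of this annulus. Near $W_n$ choose coordinates $(I,\theta)$, with $\theta\in\R/\Z$, in which the area form is $dI\wedge d\theta$ and $I<0$ on the inner side. The {\bf chamber} $C_n$ is the open region inside $W_n$ and outside the three circles $f^{i3^n}(W_{n+1})$, $i=0,1,2$.

Extend the chart of $g_n$ to a diffeomorphism $\T^*/\iota\to C_n$ such that a point $(I,\theta)$ corresponds to
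\[
e_0+\sqrt{-2I/\pi}\;e^{i\pi(1/2-\theta)}\ \text{ near }W_n,\qquad e_1+\sqrt{2I/\pi}\;e^{i\pi\theta}\ \text{ near }W_{n+1}.
\]
On $O_2$ and $O_3$, define the extension by transporting the one on $O_1$ with $f^{3^n}$ and $\hat g_n$. In this chart $f^{3^n}$ is induced by $\hat g_n$. The area form is $w\,dx\wedge dy$, where $w$ is smooth and positive on $\T$ and equals $1$ near the $e_i$. On both sides of each $W_n$, in the local coordinates at the corresponding puncture,
\begin{equation}\label{eq:k}
\frac I\pi\cos2\pi\theta=\frac{x^2-y^2}2.
\end{equation}

Consider the bands of $\hat g_n$, given by intervals $A_1,A_2$. For $l=1,2$ choose even functions $\Phi_l,\chi_l$ on $\R/\Z$ as follows.
\begin{itemize}
\item $\Phi_l=s^2/2$ in the local coordinate $s$ near $0$ and near $\frac12$, and $\Phi_l''>\|\nabla\log w\|_\infty|\Phi_l'|$ outside the interior of $\pm A_l$.
\item $0\le\chi_l\le1$, $\chi_l(0)=1$, $\chi_l(\frac12)=0$, and $\chi_l'$ is supported in the interior of $\pm A_l$.
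\end{itemize}
Put $m=\chi_1(x)\chi_2(y)$, and define functions on $C_n$ by
\[
k_n^-=m\,(\Phi_1(x)-\Phi_2(y)),\qquad k_n^+=(1-m)(\Phi_1(x)-\Phi_2(y)).
\]

Let $\eta,\eta'>0$ and $\mu=\eta m+\eta'(1-m)>0$. Let $X=(X_1,X_2)$ be the Hamiltonian vector field of $\eta k_n^-+\eta'k_n^+$. Near the closure of the complement of $\mathcal H$, the function $\mu$ does not depend on $y$. There we have
\[
\partial_yX_1=\frac\mu w\big(\Phi_2''-\Phi_2'\,\partial_y\log w\big)>0.
\]
Likewise $\partial_xX_2>0$ near the closure of the complement of $\mathcal V$. The variational equation now shows that the time-$3^n$ map $E_n$ of $X$ is admissible, as in Definition \ref{def:nh}, whenever $\eta$ and $\eta'$ are both sufficiently small. No relation between $\eta$ and $\eta'$ is needed.

Define $K_n$ to be $k_{n-1}^+$ on $C_{n-1}$, if $n\geq1$, and $k_n^-$ on $C_n$. Transport it by $f$ to the other iterates of these two chambers, up to their first return, and set it equal to $0$ elsewhere. By \eqref{eq:k}, $K_n$ is smooth across the iterates of $W_n$. It vanishes near all other walls. So if $\eta_n>0$ tend to $0$ fast enough, then
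\[
K=\sum_{n\geq0}\eta_nK_n
\]
is smooth and as $C^\infty$-small as we wish. Near $\partial\D$ it has the first form in \eqref{eq:bdry}, with $\beta=\eta_0/2\pi$.

To obtain the second form, add to $K$ the function
\[
\chi(I)\,\frac{2\beta^2I\cos^22\pi\theta}{1-\beta\cos2\pi\theta},
\]
where $\chi$ is a fixed cut-off function supported near $\partial\D$. In the chart of $C_0$ this is a cut-off of a $2$-homogeneous function, with first and second derivatives $O(\eta_0^2)$. On its support $\partial_yX_1=\partial_xX_2=\eta_0$. Hence $E_0$ remains admissible for small $\eta_0$.

The flow of $K$ preserves every iterate of every wall and chamber. The first return map of $F$ to $C_n$ lifts to a conjugate of $E_n\hat g_n$. By Lemma \ref{lem:hyp}, its periodic points are hyperbolic. Its Lyapunov exponents are non-zero almost everywhere, because almost every orbit returns to a compact set, where the metrics of $\D$ and of the chart are comparable.

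Near $W_n$, $n\geq1$, the first return map is the time-$3^n$ map of $\frac{\eta_n}\pi I\cos2\pi\theta$. Its periodic points on $W_n$ are the two hyperbolic fixed points $\theta=\pm\frac14$.

Any remaining point of $\inte\D$ lies, for every $n$, in one of the $3^n$ disks bounded by the iterates of $W_n$. Since $F$ permutes these disks cyclically, the point is not periodic. The total area of these disks is at most $2^{-n}$, so such points form a null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Apply Proposition \ref{prop:walls}, with the first form in \eqref{eq:bdry}, to a rescaled copy of the tower of Proposition \ref{prop:tower}. Glue two copies of $\D$ along their boundaries using $(I,\theta)\mapsto(-I,\frac12-\theta)$. This map preserves $dI\wedge d\theta$ and $K$. So $F$ defines a smooth area-preserving diffeomorphism of $S^2$. The only periodic points on the equator are two hyperbolic fixed points.
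\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Take the tower of Proposition \ref{prop:convex}. After reparametrizing time, $f_0$ is generated by a compactly supported Hamiltonian $G_t$ that vanishes for $t$ near $0$ and $1$, and satisfies $D^2G_t\geq-\frac72\pi\,\mathrm{Id}$. Regard it as $1$-periodic in $t$. For small $\delta>0$, put $G^\delta_t(z)=\delta^2G_t(z/\delta)$. Its time-one map $f$ is the first map of a tower with $\Delta_0\subset\inte\D$.

On $\C^2$ write $t=\arg z_2/2\pi$. Given a $1$-periodic Hamiltonian $G'_t$ on $\D$, consider the equation
\begin{equation}\label{eq:surface}
2\pi|z_1|^2+\pi|z_2|^2+G'_t(e^{-4\pi it}z_1)=2,\qquad z_1\in\D.
\end{equation}
For $G'=G^\delta$ it defines a hypersurface $\Sigma_0$. This coincides with the ellipsoid outside a region $|z_1|=O(\delta)$, and converges to it in $C^1$ as $\delta\to0$. In that region $z_2$ is bounded away from $0$, and the Hessian of the left side of \eqref{eq:surface} has the following blocks:
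\begin{itemize}
\item the $z_1z_1$-block is at least $4\pi\,\mathrm{Id}-\frac72\pi\,\mathrm{Id}$;
\item the mixed block is $O(\delta)$;
\item the $z_2z_2$-block is $2\pi\,\mathrm{Id}+O(\delta^2)$.
\end{itemize}
So $\Sigma_0$ is strictly convex for small $\delta$. Fix such a $\delta$.

Let $K$ be given by Proposition \ref{prop:walls}, with the second form in \eqref{eq:bdry}. Put
\[
G'_t=K+G^\delta_t\circ\phi_K^{-t},\qquad t\in[0,1].
\]
This Hamiltonian is $1$-periodic, equals $K$ near $\partial\D$, and has time-one map $F$. Let $\Sigma$ be defined by \eqref{eq:surface}, together with the circle $\gamma=\partial\D\times\{0\}$. Near $\gamma$, multiplying by $1-\beta\cos2\pi\theta$ turns the equation into
\begin{equation}\label{eq:binding}
2\pi|z_1|^2+\pi|z_2|^2-\beta\pi\,\frac{\operatorname{Re}(z_1\bar z_2^2)}{|z_1|}=2.
\end{equation}
Hence $\Sigma$ is smooth along $\gamma$. It converges to $\Sigma_0$ in $C^\infty$ as $K\to0$. So $\Sigma$ is strictly convex for small $K$.

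On $\Sigma\setminus\gamma$, the Hamiltonian flow of the left side of \eqref{eq:surface} satisfies $\dot t=1$. The point $e^{-4\pi it}z_1$ follows the flow of $G'_t$. Therefore $\{t=0\}$ is a global surface of section with return map $F$. By Proposition \ref{prop:walls}, assertion (ii) holds, and all closed characteristics other than $\gamma$ are hyperbolic.

For the Hamiltonian in \eqref{eq:binding}, the circle $\gamma$ is the orbit $z_1(s)=e^{4\pi is}/\sqrt\pi$, of period $\frac12$. The transverse linearized flow is generated by $\pi|z_2|^2-\beta\pi\operatorname{Re}(e^{4\pi is}\bar z_2^2)$. In the rotating coordinate $\omega=e^{-2\pi is}z_2$ this becomes the hyperbolic form $-\beta\pi\operatorname{Re}\omega^2$. After one period the frame has turned by $-\id$. So $\gamma$ is negative hyperbolic, and (i) is proved.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Let $H$ be the $2$-homogeneous function on $\R^4$ with $\Sigma=\{H=1\}$. Its Hessian is positive definite away from $0$. Let $\widetilde H$ be a regularized maximum of $H$ and $\varepsilon(1+|z|^2)$, with $\varepsilon>0$ small. Then $\widetilde H$ is smooth, has positive definite Hessian, and equals $H$ on $\{\widetilde H\geq\frac1{2m}\}$.

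The hypersurface $\{\sum_{k=1}^m\widetilde H(Z_k)=1\}\subset(\R^4)^m$ is strictly convex, and its flow is the restriction of a product flow. On any closed characteristic, some component has energy at least $1/m$. This component is a rescaled closed characteristic of $\Sigma$, possibly iterated. It contributes a multiplier outside the unit circle.
\end{proof}

\end{document}
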